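\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,bm}

\title[Serre's Conjecture II for Groups of Type $\E_7$]{Serre's Conjecture II for Groups of Type $\E_7$ via Torsors over Conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\bA}{\mathbf{A}}
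\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bSig}{\bm{\Sigma}}
\newcommand{\bSL}{\mathbf{SL}}
\newcommand{\bSO}{\mathbf{SO}}
\newcommand{\bSpin}{\mathbf{Spin}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\begin{abstract}
We prove Serre's Conjecture II for all simply connected groups of type $\E_7$: over a perfect field of cohomological dimension at most 2, every torsor under such a group is trivial. This was known when the Tits algebra has index at most 4, and we settle the remaining case of index 8. It follows that groups of type $\E_7$ over these fields are classified by their Tits algebras. The proof rests on modifications of torsors over conics. Along the way we show that, in characteristic zero and cohomological 2-dimension at most 3, the Rost invariant has trivial kernel for isotropic groups of type $\E_7$ whose Tits algebra has index 4.
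\end{abstract}
\maketitle

\section{Introduction}

The invariance group of a Freudenthal triple system is simply connected of type $\E_7$. To account for all groups of this type, one must allow twisted triple systems, in which the endomorphism ring of the 56-dimensional space is replaced by a central simple algebra of degree 56 \cite{Gar2}. The Brauer class of this algebra is the \emph{Tits algebra} of the group, and its index is 1, 2, 4 or 8. Deciding whether two such systems are isomorphic is a problem about torsors.

This dictionary is exploited in \cite{Als}, where non-trivial torsors over rings are shown to produce non-isomorphic isotopes of Brown algebras. Over fields, a central problem points the other way: one wants to show that torsors are trivial when the field is small enough. Serre's Conjecture II, from 1962, predicts that $H^1(k,\bG)=1$ whenever $k$ is a perfect field of cohomological dimension at most 2 and $\bG$ is semisimple and simply connected; see \cite{Ser}.

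The conjecture was proved by Merkurjev and Suslin for inner type $\A$, and by Bayer-Fluckiger and Parimala \cite{BP} for the other classical groups and for types $\G_2$ and $\F_4$. It also holds over function fields of complex surfaces \cite{dJHS}. For type $\E_7$ over a general field, the split case follows from the work of Chernousov \cite{Che}, Garibaldi \cite{Gar1} and Gille \cite{Gil2}, and the best result known to us, due to Chernousov and Gille, covers Tits algebras of index at most 4; see \cite{Gil3}. The restriction is a real one, since the constructions of Merkurjev \cite{Mer} show that dimension 2 puts no bound on the index of a Brauer class of exponent 2. The groups of index 8 are anisotropic, and have relative rank at most 1 over every quadratic extension.

In this paper we remove the restriction. We consider the following questions.
\begin{enumerate}
\item Does Serre's Conjecture II hold for every group of type $\E_7$?
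\item Over a field as in the conjecture, is such a group determined by its Tits algebra?
\item Over fields of larger dimension, does the Rost invariant detect the trivial torsor under a non-split group of type $\E_7$?
\end{enumerate}
We answer the first two questions in the affirmative (Theorem \ref{Tmain} and Corollaries \ref{Cperfect} and \ref{Cclass}). We also answer the third in the affirmative for isotropic groups whose Tits algebra has index 4, over fields of characteristic zero and cohomological 2-dimension at most 3 (Theorem \ref{TRost}). This last result is the main step towards the other two. The conjecture for types $\E_6$ and $\E_8$ and for trialitarian $\D_4$ is not addressed here.

Our tool is a descent from the function field of a conic. If a group acquires an extremal element over such a field, then the degree of this element can be lowered by twisting the group along subgroups of type $\A_1$. This is a group-theoretic counterpart of Rost's analysis \cite{Ros} of quadratic forms that become isotropic over a conic. We pass through a tower of four conics, at the top of which the group is split and Garibaldi's theorem \cite{Gar1} applies. On the way down, we control each twist by finding a subgroup of type $\A_1$ that commutes with it. The device of intersecting a parabolic subgroup with its conjugate, which we also use, is a standard one from \cite{Che} and \cite{Gil2}. Relations between the Rost invariant and isotropy for trivial Tits algebras have been obtained by motivic methods in \cite{GPS} and \cite{GHZ}; we do not rely on these.

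Section 2 collects definitions and the known results that we need. In Section 3 we construct commuting subgroups of type $\A_1$, and in Section 4 we prove the descent result for conics. These are combined in Section 5 to study the kernel of the Rost invariant. Section 6 contains the proof of the conjecture for type $\E_7$ and its consequences.

\subsection*{Notation}
All fields have characteristic zero, except in Section \ref{Scons}. We write $\overline F$ for an algebraic closure of $F$, and set $H^n(F)=H^n(F,\Z/2)$. By the Milnor conjecture \cite{OVV}, \cite{Voe}, which we use freely, this is a subgroup of $H^n(F,\Q/\Z(n-1))$, and it is isomorphic to $I^nF/I^{n+1}F$ through the invariant $e_n$.

Brauer groups are written additively, and we do not distinguish notationally between an algebra and its class. Quaternion algebras may be split. The norm form of a quaternion algebra $H$ is denoted by $n_H$. The \emph{reduced dimension} of a module over a central simple algebra of degree $m$ is its dimension divided by $m$.

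Algebraic groups are denoted by boldface letters, and groups of type $\D_6$ and $\E_7$ are always simply connected. The twist of $\bG$ by $\xi\in H^1(F,\bG)$ is written ${}_\xi\bG$. Simple roots are numbered as in Bourbaki, and $\alpha_0$ is the lowest root.

\section{Basic Definitions}

\subsection{Fundamental Subgroups}
Let $\bG$ be a group of type $\D_6$ or $\E_7$ over $F$.

\begin{Def}
An $F$-subgroup $\bA$ of $\bG$ is \emph{fundamental} if, over $\overline F$, it is generated by the root groups of a pair of opposite roots. Then $\bA\simeq\bSL_1(Q)$ for a quaternion algebra $Q$, and we say that $\bA$ is \emph{of type $Q$}.
\end{Def}

Equivalently, $\bA$ is a subgroup of type $\A_1$ and Dynkin index 1. An element of the Lie algebra $\fg$ of $\bG$ is \emph{extremal} if, over $\overline F$, it is a root vector for some maximal torus. The lines spanned by extremal elements form a projective homogeneous variety $\bX(\bG)$. Any two such lines are root lines for a common torus. Hence either they are \emph{opposite}, meaning that they generate the Lie algebra of a fundamental subgroup, or they lie in the nilradical of a Borel subalgebra.

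The group $\bG$ has a split fundamental subgroup if and only if $\bX(\bG)$ has an $F$-point. In that case the $F$-points of $\bX(\bG)$ are dense. Moreover, all split fundamental subgroups are conjugate under $\bG(F)$, since this holds for pairs of opposite parabolic subgroups of a given type \cite{BT}.

\begin{Def}
Let $\bA\subset\bG$ be fundamental and $\xi\in H^1(F,\bA)$. We call ${}_\xi\bG$ an \emph{elementary twist of $\bG$ along $\bA$}. If $C$ is a conic over $F$ and $\xi$ is trivial over $F(C)$, we call it a \emph{$C$-twist}.
\end{Def}

\begin{Rk}\label{Rtwist}
The group ${}_\xi\bG$ contains ${}_\xi\bA\simeq\bA$, and twisting does not affect the centralizer of $\bA$. Thus every subgroup commuting with $\bA$ persists in ${}_\xi\bG$. Being a $C$-twist is a symmetric relation, and a $C$-twist of $\bG$ is isomorphic to $\bG$ over $F(C)$.
\end{Rk}

\subsection{Centralizers}\label{Scent}
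Now let $\bG$ be of type $\E_7$, with Tits algebra $D$ \cite{Tit2}. Twisting by a $\bG$-torsor does not change $D$. Conversely, any group of type $\E_7$ with Tits algebra $D$ is such a twist.

Let $\bA\subset\bG$ be fundamental of type $Q$. Its centralizer $\bS$ is of inner type $\D_6$ and contains the centre of $\bA$. Indeed, over $\overline F$ we may take $\bA$ to correspond to $\pm\alpha_0$; as $-\alpha_0$ is the first fundamental weight, $\bS$ is then the derived group of the corresponding Levi subgroup. Under $\bA\times\bS$ we have the decompositions
\[56=(2,12)+(1,32)\qquad\text{and}\qquad 133=(3,1)+(1,66)+(2,32').\]
Therefore $\bS=\bSpin(h)$, where $h$ is a form of orthogonal type and trivial discriminant on a module $V$ of reduced dimension 12 over the division algebra in the class $D+Q$. The Tits algebras of the two half-spin representations are $D$ and $Q$. If $D+Q=0$, then $h$ is a quadratic form with Clifford invariant $D$.

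A subgroup of $\bS$ is fundamental in $\bS$ if and only if it is so in $\bG$. Such a subgroup is one of the two factors of $\bSpin(U)$ for a unique non-degenerate submodule $U\subset V$ of reduced dimension 4, which we call its \emph{support}. If the two factors are of types $H_1$ and $H_2$, then $\End(U)\simeq H_1\otimes H_2$ \cite[\S15]{KMRT}. Fundamental subgroups with orthogonal supports commute.

\begin{Lma}\label{Lred}
Let $\bA\subset\bG$ be fundamental of type $Q$, with centralizer $\bS$, and let $\xi\in H^1(F,\bG)$. If ${}_\xi\bG$ has a fundamental subgroup of type $Q$, then $\xi$ comes from $H^1(F,\bS)$.
\end{Lma}

\begin{proof}
Over $\overline F$, fundamental subgroups are conjugate and all automorphisms of $\bA$ are inner. Hence the embeddings of $\bA$ in $\bG$ with fundamental image form the homogeneous space $\bG/\bS$. By hypothesis, its twist by $\xi$ has an $F$-point.
\end{proof}

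\subsection{Tits Indices}\label{Sindex}
By \cite{Tit1}, if $\bG$ is isotropic and not split, then its circled vertices and its anisotropic kernel are as in one of the following columns.
\[\begin{array}{c|c|c|c|c|c}
\{7\}&\{6\}&\{1\}&\{1,6\}&\{1,6,7\}&\{1,3,4,6\}\\ \hline
\E_6&\D_5\times\A_1&\D_6&\D_4\times\A_1&\D_4&\A_1^3
\end{array}\]
The last column occurs with $D$ any prescribed quaternion division algebra. If the vertex 7, 6 or 1 is circled, then the index of $D$ divides 1, 2 or 4, respectively. In particular, $\bG$ is anisotropic if $D$ has index 8, and only the column $\{1\}$ can occur if $D$ has index 4.

The vertex 1 is circled if and only if $\bG$ has a split fundamental subgroup.

\begin{Def}
The group $\bG$ is \emph{doubly isotropic} if it has two commuting split fundamental subgroups.
\end{Def}

This holds if and only if the vertices 1 and 6 are both circled. By conjugacy, the centralizer of \emph{every} split fundamental subgroup then contains another one.

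\begin{Lma}\label{Lquad}
If $\bG$ is isotropic and is split by a quadratic extension $K$ of $F$, then the vertex 1 is circled.
\end{Lma}

\begin{proof}
Otherwise the anisotropic kernel has a factor of inner type $\E_6$ or $\D_5$, which is split by $K$. A Borel subgroup of this factor over $K$ is opposite to its conjugate, as their intersection would otherwise contain a non-trivial unipotent $F$-subgroup. The intersection is thus an anisotropic maximal torus split by $K$, on whose characters the Galois group acts by $-1$. But for inner types the Galois group acts through the Weyl group, and the Weyl groups of $\E_6$ and $\D_5$ do not contain $-1$.
\end{proof}

\subsection{The Rost Invariant and Conics}
For any absolutely simple, simply connected group $\bG$, let $r:H^1(F,\bG)\to H^3(F,\Q/\Z(2))$ denote the Rost invariant \cite{GMS}, \cite[\S31]{KMRT}. We use the following facts.
\begin{enumerate}
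\item[(R1)] The invariant $r$ is compatible with inclusions of Dynkin index 1, such as those of $\bA$ and $\bS$ above. Under the twisting bijection $H^1(F,{}_\xi\bG)\to H^1(F,\bG)$, it is translated by $r(\xi)$ \cite{Gil1}.
\item[(R2)] For a quaternion algebra $Q$, every element of $H^1(F,\bSL_1(Q))=F^*/\Nrd(Q^*)$ comes from the centre. We have $r(\lambda)=(\lambda)\cup Q$, and $r$ has trivial kernel. For a quadratic form $q$ and a $\bSpin(q)$-torsor with associated form $q'$, the invariant is $e_3(q'\perp-q)$.
\item[(R3)] For the split group of type $\E_7$ over any field, $r$ has trivial kernel \cite{Gar1}.
\end{enumerate}

Next let $H$ be a quaternion division algebra over $F$, with conic $C$.
\begin{enumerate}
\item[(C1)] The only non-zero Brauer class split by $F(C)$ is $H$. An anisotropic quadratic form that is hyperbolic over $F(C)$ is divisible by $n_H$ \cite{Lam}. The kernel of $H^3(F)\to H^3(F(C))$ consists of the classes $(\mu)\cup H$ with $\mu\in F^*$ \cite{Ara}.
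\item[(C2)] An anisotropic skew-hermitian form over $H$ stays anisotropic over $F(C)$ \cite{Dej}, \cite{PSS}.
\item[(C3)] Every class in $H^n(F(C),\Q_2/\Z_2(n-1))$ that is unramified on $C$ comes from $F$ \cite[Proposition A.1]{KRS}.
\end{enumerate}
Note also that if $C$ has a point over $K$, then $K(C)$ is purely transcendental over $K$. A group that is split by $F(C)$ is therefore split by $K$.

\section{Commuting Subgroups}
In this section $\bG$ is of type $\E_7$ over $F$, has Tits algebra $D$, and contains a split fundamental subgroup. Given an arbitrary fundamental subgroup, we look for others that commute with it. The starting point is that three extremal elements in general position generate a Lie algebra of type $\A_2$, as observed in \cite{CSUW}.

\begin{Lma}\label{LJ}
Let $\bA\subset\bG$ be fundamental. There exist a split fundamental subgroup $\bSig$, with centralizer $\bSpin(h)$ acting on $V$, and a skew-adjoint operator $J$ on $V$ with $J^2\in F^*$, having the following property. For every non-degenerate $J$-stable submodule $U\subset V$ of reduced dimension 4, the two factors of $\bSpin(U)$ are defined over $F$, and the one that commutes with $J$ also commutes with $\bA$.
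\end{Lma}

\begin{proof}
We first work over $\overline F$. Let $\bN_0\simeq\bSL_3$ be the subgroup with simple roots $\alpha_0,\alpha_1$, and let $\bA_0\subset\bN_0$ correspond to $\pm\alpha_0$. The centralizer $\bS_0$ of $\bA_0$ in $\bG$ has simple roots $\alpha_2,\dots,\alpha_7$. The centralizer of $\bA_0$ in $\bN_0$ is the one-dimensional torus defined by $\alpha_0^\vee+2\alpha_1^\vee$. Among the simple roots of $\bS_0$, this cocharacter pairs non-trivially only with $\alpha_3$, which is a half-spin vertex. Hence a generator of the Lie algebra of the torus acts on the 12-dimensional representation with two opposite non-zero eigenvalues. Its centralizer in $\bS_0$ has dimension 36. The derived group of this centralizer has simple roots $\alpha_2,\alpha_4,\dots,\alpha_7$, and thus commutes with $\bN_0$.

The conjugates of $\bN_0$ under $\bS_0$ therefore form a family of dimension $66-36=30$. Each of them has a 3-dimensional variety of extremal lines, and is generated by $\bA_0$ and the root group of a general such line. Since $\bX(\bG)$ is irreducible of dimension 33, it follows that a general extremal line of $\bG$ generates, together with $\bA_0$, a conjugate of $\bN_0$.

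Now return to $F$. As the $F$-points of $\bX(\bG)$ are dense, there is an extremal element $x\in\fg$ whose root group generates, together with $\bA$, an $F$-subgroup $\bN$ that is geometrically conjugate to $\bN_0$. By the Jacobson--Morozov theorem in $\bN$, the element $x$ lies in the Lie algebra of a split fundamental subgroup $\bSig\subset\bN$. Let $J$ span the Lie algebra of the centralizer of $\bSig$ in $\bN$. By the first paragraph, $J^2\in F^*$, and the derived group of the centralizer of $J$ in $\bSpin(h)$ commutes with $\bN$, hence with $\bA$.

Finally let $U$ be as in the statement. The restriction of $J$ to $U$ is skew-adjoint with scalar square, so it lies in the Lie algebra of one of the two factors of $\bSpin(U)$. Both factors are thus defined over $F$. The other factor commutes with $J$ on $U$ and acts trivially on $U^\perp$. It therefore lies in the derived group above.
\end{proof}

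We apply this in two situations, according to the index of $D$.

\begin{Lma}\label{Ltwo}
Assume that $D$ is represented by a quaternion algebra and that $\bG$ is doubly isotropic. Then every fundamental subgroup $\bA$ commutes with a fundamental subgroup of type $D$.
\end{Lma}

\begin{proof}
Choose $\bSig$ and $J$ as in Lemma \ref{LJ}. Since $\bSpin(h)$ has a split fundamental subgroup, the variety of totally isotropic submodules $\Pi\subset V$ of reduced dimension 2 has a dense set of $F$-points.

Over $\overline F$, the alternating form $h(x,Jy)$ is non-zero on some isotropic plane. For instance, if $e_i$ and $f_i$ are dual bases of the eigenspaces of $J$, one may take the span of $e_1+f_2$ and $e_2-f_1$. We can thus choose $\Pi$ over $F$ so that the pairing between $\Pi$ and the totally isotropic submodule $J\Pi$ is perfect. Then $U=\Pi\oplus J\Pi$ is non-degenerate and $J$-stable.

One factor of $\bSpin(U)$ preserves $\Pi$ and acts on it as $\bSL(\Pi)\simeq\bSL_1(D)$. As $J$ does not preserve $\Pi$, it lies in the Lie algebra of the other factor. The first factor therefore commutes with $J$, and hence with $\bA$.
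\end{proof}

\begin{Lma}\label{Lfour}
Assume that $D$ has index 4. Let $\bA$ be fundamental, choose $\bSig$ and $J$ as in Lemma \ref{LJ}, and let $W\subset V$ be a submodule of reduced dimension at least 8. Then there is a fundamental subgroup of $\bSpin(h)$ that has support in $W$, commutes with $\bA$, and is of a type $H$ for which $D+H$ has index 2.
\end{Lma}

\begin{proof}
Take $D$ to be a division algebra. Then $V$ has rank 3 over $D$, and $h$ is anisotropic by Section \ref{Sindex}. In particular $F[J]$ is a field, and $V$ is a module over the simple algebra $D\otimes F[J]$. A simple module over this algebra has rank 1 or 2 over $D$. This rank divides 3, so it is 1.

Since $W$ and $JW$ have rank at least 2, the $J$-stable submodule $W\cap JW$ is non-zero. It thus contains a $J$-stable submodule $U$ of rank 1, which is non-degenerate as $h$ is anisotropic. Lemma \ref{LJ} provides a factor $\bSL_1(H)$ of $\bSpin(U)$ commuting with $\bA$. If the other factor is $\bSL_1(H')$, then $D=H+H'$. Both $H$ and $H'$ are division algebras since $D$ has index 4, and the claim follows.
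\end{proof}

\section{Twists over Conics}
The next result is our means of descending from the function field of a conic. We prove it by modifying the trivial torsor at a point of degree 2.

\begin{Prp}\label{Pchain}
Let $\bG$ be of type $\D_6$ or $\E_7$ over $F$, and let $C$ be the conic of a quaternion division algebra $H$. Assume that $\bG$ has a split fundamental subgroup over $F(C)$. Then there is a sequence
\[\bG=\bG_0,\ \bG_1,\ \dots,\ \bG_m\]
of groups over $F$, each a $C$-twist of the previous one, such that $\bG_m$ is isotropic or has a fundamental subgroup of type $H$.
\end{Prp}

\begin{proof}
The hypothesis gives a morphism $C\to\bX(\bG)$, that is, a line subbundle $\cL$ of $\fg\otimes\cO_C$ with extremal fibres. We argue by induction on $n=-\deg\cL\geq0$. If $n=0$, then the morphism is constant and $\bG$ is isotropic.

In general, choose a point $P\in C$ of degree 2, with residue field $K$. Let $e\in\fg\otimes K$ span the fibre of $\cL$ at $P$, and let $\bar e$ be its conjugate. If $e$ and $\bar e$ are not opposite, then their span is defined over $F$ and consists of nilpotent elements, so $\bG$ is isotropic. We may thus assume that they are opposite. They then generate the Lie algebra of a fundamental subgroup $\bA=\bSL_1(Q)$, which is defined over $F$.

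Let $\lambda$ be the coroot of $\bA_K$ defining the grading
\[\fg\otimes K=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2,\qquad \fg_2=Ke,\quad\fg_{-2}=K\bar e,\]
and let $\cO=K[[\pi]]$ be the completed local ring of $C$ at $P$. The extremal lines opposite to $\bar e$ form an open subset of $\bX(\bG)_K$, on which the unipotent group with Lie algebra $\fg_{-2}\oplus\fg_{-1}$ acts simply transitively. Hence $\cL$ is generated over $\cO$ by an element
\[v=\Ad\big(\exp(s\bar e)\exp(w)\big)e,\qquad s\in\pi\cO,\quad w\in\fg_{-1}\otimes_K\pi\cO.\]
Set $\gamma=\exp(s\bar e)\lambda(\pi)^{-1}\in\bA(K((\pi)))$. The $j$th term of $\Ad(\exp w)e$ lies in $\fg_{2-j}\otimes_K\pi^j\cO$, and $\Ad\lambda(\pi)$ multiplies it by $\pi^{2-j}$. Therefore
\begin{equation}\label{Ev}
\Ad(\gamma)^{-1}v=\pi^2v',\qquad\text{where $v'$ is a primitive vector of }\fg\otimes\cO.
\end{equation}

Let $\cE$ be the $\bA$-torsor over $C$ obtained by gluing the trivial torsors over $C\setminus P$ and over $\cO$ along $\gamma$. The vector bundle $\cE\times^{\bA}\fg$ agrees with $\fg\otimes\cO_C$ away from $P$, and its completed stalk at $P$ is $\Ad(\gamma)(\fg\otimes\cO)$. By \eqref{Ev}, it contains $\cL(2P)$ as a line subbundle with extremal fibres. This subbundle has degree $-(n-4)$.

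Over $\overline F$, the torsor $\cE$ is given by a vector bundle $\cO(d)\oplus\cO(-d)$ on the projective line, with $d\geq0$. Suppose first that $d=0$. Then the sections of $\cE$ over $C$ form an $\bA$-torsor $\xi$ over $F$, whose pull-back to $C$ is $\cE$. As $\cE$ is generically trivial, ${}_\xi\bG$ is a $C$-twist of $\bG$. Moreover $\cE\times^{\bA}\fg\simeq{}_\xi\fg\otimes\cO_C$, so the induction hypothesis applies to ${}_\xi\bG$.

Suppose next that $d>0$. The subbundle $\cO(d)$ is then canonical, so the corresponding Borel subgroup of the automorphism group scheme of $\cE$ descends to $C$. At the generic point this group scheme is $\bA_{F(C)}$. Hence $Q$ is split by $F(C)$. By (C1), either $Q$ is split, in which case $\bG$ is isotropic, or $Q\simeq H$. This completes the proof.
\end{proof}

\section{The Kernel of the Rost Invariant}
We now treat Tits algebras of index 1, 2 and 4 in turn, each case serving as input to the next. In each case we show that the last group in Proposition \ref{Pchain} is isotropic, and then work backwards along the sequence by means of Section 3.

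\subsection{Trivial Tits Algebras}

\begin{Prp}\label{Pone}
Let $\bG$ be of type $\E_7$ over $F$, with trivial Tits algebra. If $\bG$ is split by the function field of a conic $C$, then it is doubly isotropic.
\end{Prp}

\begin{proof}
We may assume that $C$ is the conic of a division algebra $H$. Take a sequence $\bG_0,\dots,\bG_m$ as in Proposition \ref{Pchain}. Every $\bG_i$ is split by $F(C)$, and hence by a quadratic extension of $F$.

We claim that if $\bG_i$ is isotropic, then it is doubly isotropic. By Lemma \ref{Lquad}, the only alternative is that its anisotropic kernel is $\bSpin(\psi)$, where $\psi$ is an anisotropic 12-dimensional quadratic form with trivial discriminant and trivial Clifford invariant. This form is hyperbolic over $F(C)$. By (C1), it is the product of $n_H$ and a 3-dimensional form. Its Clifford invariant is then $H\neq0$, which is a contradiction.

Next we show that $\bG_m$ is isotropic. If it has a fundamental subgroup of type $H$, then the centralizer of this subgroup is the spin group of a skew-hermitian form over $H$. The centralizer is split by $F(C)$, so it is isotropic by (C2).

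Finally, assume that $\bG_{i+1}$ is doubly isotropic. The group $\bG_i$ is a twist of $\bG_{i+1}$ along a fundamental subgroup, which by Lemma \ref{Ltwo} commutes with a split fundamental subgroup. By Remark \ref{Rtwist}, $\bG_i$ is isotropic, and hence doubly isotropic. We conclude by descending induction.
\end{proof}

\subsection{Tits Algebras of Index 2}

\begin{Prp}\label{Ptwo}
Assume that $H^5(F)=0$. Let $\bG$ be a doubly isotropic group of type $\E_7$ over $F$ whose Tits algebra $D$ is a quaternion division algebra. If $\xi\in H^1(F,\bG)$ and $r(\xi)=0$, then ${}_\xi\bG$ is doubly isotropic.
\end{Prp}

\begin{proof}
Let $C$ be the conic of $D$. By Lemma \ref{Ltwo}, $\bG$ has a fundamental subgroup of type $D$ that commutes with a split one. Its centralizer is the spin group of the sum of two hyperbolic planes and an 8-dimensional quadratic form $q$. The form $q$ has trivial discriminant and Clifford invariant $D$. An 8-dimensional form with trivial discriminant and Clifford invariant of index 2 is divisible by a binary form \cite[Example 9.12]{Kne}. Hence there is a quadratic extension $K=F(\sqrt a)$ over which $q$ is hyperbolic. This field splits $D$, and therefore $\bG$. By (R3) it also splits ${}_\xi\bG$.

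Over $F(C)$, the form $q$ lies in $I^3$, so it is similar to a Pfister form. It thus becomes hyperbolic over the function field of some conic over $F(C)$. That field splits $\bG$, and by (R3) it splits ${}_\xi\bG$. By Proposition \ref{Pone}, ${}_\xi\bG$ is doubly isotropic over $F(C)$.

We may therefore apply Proposition \ref{Pchain}, and obtain a sequence of $C$-twists ${}_\xi\bG=\bG_0,\dots,\bG_m$. Every $\bG_i$ is doubly isotropic over $F(C)$. Every $\bG_i$ is also split by $K$, since it is isomorphic to $\bG_0$ over the purely transcendental extension $K(C)$ of $K$. We make two claims.

\medskip

\emph{First, if $\bG_i$ is isotropic, then it is doubly isotropic.} By Lemma \ref{Lquad}, it has a split fundamental subgroup. The centralizer of this subgroup is the spin group of a skew-hermitian form over $D$. The form is isotropic over $F(C)$, and hence over $F$ by (C2). Thus $\bG_i$ has rank at least 2, and the claim follows from the table in Section \ref{Sindex}.

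\medskip

\emph{Second, if $\bG_i$ has a fundamental subgroup $\bA$ of type $D$, then it is isotropic.} The centralizer of $\bA$ is $\bSpin(\psi)$ for a 12-dimensional quadratic form $\psi$, which we may assume to be anisotropic. It is hyperbolic over $K$, so
\[\psi\simeq\langle1,-a\rangle\otimes\varphi,\qquad\varphi=\langle c_1,\dots,c_6\rangle.\]
We regard $\varphi$ as an anisotropic hermitian form over $K$, with trace form $\psi$.

Write $D=K\oplus jK$, with $j^2=b\in F^*$, and put $\iota=\sqrt a\in K$. Over $F(C)$, the skew-hermitian form $\langle c_1\iota,\dots,c_6\iota\rangle$ over $D$ is Morita equivalent to a quadratic form similar to $\psi$. The latter is isotropic, because $\bG_i$ is doubly isotropic over $F(C)$. By (C2), the skew-hermitian form has an isotropic vector $(x_s+jy_s)_s$ over $F$, with $x_s,y_s\in K$. In view of the identity
\[\overline{(x+jy)}\,\iota\,(x+jy)=\iota\,(x\bar x+by\bar y)-2j\iota xy\qquad(x,y\in K),\]
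the vectors $(\bar x_s)_s$ and $(y_s)_s$ are orthogonal for $\varphi$, and their values are $-bc$ and $c$ for some $c\in F^*$. Hence $\psi$ contains $c\,n_D$. In particular, it contains a 3-dimensional subform $\rho$ with $\bSpin(\rho)\simeq\bSL_1(D)$.

Embed $\bSL_1(D)$ diagonally in $\bA\times\bSpin(\rho)$, and thence in $\bG_i$. Over $\overline F$, the image is diagonal in the three fundamental subgroups attached to $\alpha_0$, $\alpha_7$ and the highest root of $\D_6$. The sum of the corresponding positive coroots is twice the seventh fundamental coweight. This is the class $(3\A_1)''$, so the connected centralizer of the image is of type $\F_4$ \cite[13.1]{Car}. It is thus the automorphism group of an Albert algebra over $F$.

This group contains $\bSpin(\rho^\perp)$, which is of type $\mathrm B_4$, so the Albert algebra is reduced. Its invariant $f_5$ lies in $H^5(F)=0$. The automorphism group of a reduced Albert algebra with $f_5=0$ is isotropic \cite[\S9]{Ser}. This proves the second claim.

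\medskip

By the two claims, $\bG_m$ is doubly isotropic. Assume that $\bG_{i+1}$ is doubly isotropic. By Lemma \ref{Ltwo} and Remark \ref{Rtwist}, $\bG_i$ has a fundamental subgroup of type $D$, so it too is doubly isotropic. We conclude by descending induction.
\end{proof}

\subsection{Tits Algebras of Index 4}
Here we need a result on classical groups. It is essentially a consequence of Berhuy's classification of skew-hermitian forms by cohomological invariants \cite{Ber}, whose argument we follow.

\begin{Lma}\label{LD6}
Assume that $\cd_2F\leq3$. Let $\bS=\bSpin(h)$ be of inner type $\D_6$, where $h$ is a form over an algebra of index at most 2. If $\eta,\eta'\in H^1(F,\bS)$ have the same Rost invariant and ${}_{\eta'}\bS$ has a split fundamental subgroup, then $\eta=\eta'$.
\end{Lma}

\begin{proof}
By twisting, we may assume that $\eta'$ is trivial. Let $h'$ be the form associated to $\eta$, and let $H$ be the quaternion algebra in the class of the underlying algebra. We first show that $h'\simeq h$. If $H$ is split, this follows from (R2), since $I^4F=0$.

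Otherwise let $C$ be the conic of $H$. Over $F(C)$, the form $h'\perp-h$ is Morita equivalent to a quadratic form $\delta$, and $\delta\in I^4F(C)$ by (R2). The algebra $H$ is split over each local ring of $C$, so $\delta$ is similar to a form that is regular over that ring. As $e_4$ is invariant under similarity, $e_4(\delta)$ is unramified on $C$. It vanishes by (C3), since $\cd_2F\leq3$. Thus $\delta$ lies in $I^5F(C)$, which is zero. By (C2), $h'\perp-h$ is hyperbolic, and $h'\simeq h$.

Next we show that the image of $\eta$ in $H^1(F,\bSO(h))$ is trivial. If $H$ is split, this holds because $h$ has an improper isometry. Otherwise there is only one other class with underlying form $h$, and twisting by it interchanges the Tits algebras of the half-spin representations. These differ by $H\neq0$ \cite[9.14]{KMRT}, whereas twisting by $\eta$ preserves each of them.

Hence $\eta$ comes from the kernel $\bmu_2$ of $\bS\to\bSO(h)$. Let $U$ be the support of a split fundamental subgroup. Then $\bmu_2$ is contained in $\bSpin(U)\simeq\bSL_2\times\bSL_1(H)$. Since $H^1(F,\bSL_2)=1$, the class $\eta$ comes from $\bSL_1(H)$, and it is trivial by (R1) and (R2).
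\end{proof}

\begin{Thm}\label{TRost}
Assume that $\cd_2F\leq3$, and let $\bG$ be an isotropic group of type $\E_7$ over $F$ whose Tits algebra $D$ has index 4. Then the Rost invariant has trivial kernel on $H^1(F,\bG)$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lfour}, $\bG$ contains commuting fundamental subgroups $\bSig$ and $\bM$, where $\bSig$ is split and $\bM$ is of a type $H$ such that $D+H$ has index 2. The algebra $H$ is a division algebra; let $C$ be its conic. Call a group of type $\E_7$ \emph{good} if its Tits algebra is $D$ and it has a split fundamental subgroup commuting with one of type $H$. We proceed in three steps.

\medskip

\emph{Step 1. Let $\zeta\in H^1(F,\bG)$ satisfy $r(\zeta)=(\mu)\cup H$ for some $\mu\in F^*$, and assume that ${}_\zeta\bG$ has a fundamental subgroup of type $H$. Then $\zeta$ comes from $H^1(F,\bM)$. In particular, ${}_\zeta\bG$ is good.}

By Lemma \ref{Lred}, $\zeta$ comes from a class $\eta\in H^1(F,\bS)$, where $\bS$ is the centralizer of $\bM$. The group $\bS$ contains $\bSig$, and its underlying algebra $D+H$ has index 2. The centre $\bmu_2$ of $\bM$ is central in $\bS$. Let $\eta'\in H^1(F,\bS)$ be the image of $(\mu)\in H^1(F,\bmu_2)$. Computing in $\bG$ by means of (R1) and (R2), we find that $r(\eta')=(\mu)\cup H=r(\eta)$. Moreover ${}_{\eta'}\bS\simeq\bS$. Lemma \ref{LD6} gives $\eta=\eta'$, so $\zeta$ comes from the centre of $\bM$. The last assertion follows from Remark \ref{Rtwist}.

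\medskip

\emph{Step 2. A $C$-twist of a good group is good.}

Let $\bG'$ be good, let $\bA\subset\bG'$ be fundamental, and let $\eta\in H^1(F,\bA)$ be trivial over $F(C)$. By (R2) and (C1), $r(\eta)=(\mu)\cup H$ for some $\mu\in F^*$.

Choose a split fundamental subgroup $\bSig'$ and an operator $J$ for $\bA$ as in Lemma \ref{LJ}. As all split fundamental subgroups are conjugate, the centralizer of $\bSig'$ contains a fundamental subgroup $\bM'$ of type $H$. Apply Lemma \ref{Lfour}, taking for $W$ the orthogonal complement of the support of $\bM'$. We obtain a fundamental subgroup $\bM_1$ that commutes with all three of $\bA$, $\bSig'$ and $\bM'$, and whose centralizer $\bS_1$ has an underlying algebra of index 2.

Let $\eta'\in H^1(F,\bM')$ be the class of $\mu$. The images of $\eta$ and $\eta'$ in $H^1(F,\bS_1)$ have the same Rost invariant, and ${}_{\eta'}\bS_1$ contains $\bSig'$. By Lemma \ref{LD6}, these images coincide. Thus ${}_\eta\bG'\simeq{}_{\eta'}\bG'$, and the latter group is good by Remark \ref{Rtwist}.

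\medskip

\emph{Step 3. Conclusion.}

Let $\xi\in H^1(F,\bG)$ with $r(\xi)=0$. Over $F(C)$, the group $\bG$ is doubly isotropic, and its Tits algebra has index 2 by (C1). Since $\cd_2F(C)\leq4$, Proposition \ref{Ptwo} shows that ${}_\xi\bG$ is doubly isotropic over $F(C)$.

We claim that a sequence of $C$-twists leads from ${}_\xi\bG$ to a group having a fundamental subgroup of type $H$. By Proposition \ref{Pchain}, we reach either such a group or an isotropic one. In the second case, the group reached has a split fundamental subgroup. The centralizer of this subgroup is of type $\D_6$, and has a split fundamental subgroup over $F(C)$. We continue by applying Proposition \ref{Pchain} to the centralizer; its $C$-twists induce $C$-twists of the ambient group. The centralizer never becomes isotropic, since a group of type $\E_7$ with Tits algebra of index 4 has rank at most 1. This proves the claim.

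By (R1), (R2) and (C1), the last group of the sequence is ${}_\zeta\bG$ for a class $\zeta$ whose Rost invariant is of the form $(\mu)\cup H$. It is good by Step 1. Applying Step 2 backwards along the sequence, we find that ${}_\xi\bG$ is good. By Step 1 again, $\xi$ comes from $H^1(F,\bM)$, and it is trivial by (R1) and (R2).
\end{proof}

\section{Torsors in Dimension Two}

\subsection{The Proof of the Conjecture}
In this subsection $k$ is a field of characteristic zero with $\cd k\leq2$. Its finite extensions have the same property. Over these fields the Rost invariant vanishes and $I^3=0$. By (R2), we also have $H^1(k,\bSL_1(Q))=1$ for every quaternion algebra $Q$.

\begin{Rk}\label{RBP}
Let $\bG$ be of type $\E_7$ over $k$ and $\xi\in H^1(k,\bG)$. If $\bG$ and ${}_\xi\bG$ have fundamental subgroups of the same type, then $\xi$ is trivial. Indeed, by Lemma \ref{Lred} it comes from a simply connected group of type $\D_6$, and the conjecture holds for such groups by \cite{BP}.
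\end{Rk}

The next lemma is the case known from the work of Chernousov and Gille \cite{Che}, \cite{Gil2}, \cite{Gil3}. We include a short proof, since we need the isotropy statement.

\begin{Lma}\label{Lsmall}
Let $\bG$ be of type $\E_7$ over $k$, with Tits algebra $D$ of index at most 4. Then $\bG$ has a split fundamental subgroup, and $H^1(k,\bG)=1$.
\end{Lma}

\begin{proof}
By Remark \ref{RBP}, the first assertion, applied to all twists of $\bG$, implies the second. We argue by induction on the index, over all fields at once. If $D$ is trivial, then $\bG$ is split by (R3).

Otherwise, Albert's theorem provides a quadratic extension $K$ of $k$ that halves the index. By induction, $\bG_K$ is the only group of type $\E_7$ over $K$ with Tits algebra $D_K$. Thus either it is split, or its circled vertices are $\{1,3,4,6\}$. In both cases it has parabolic subgroups of type 3. These form a rational variety over $K$, and their type is self-opposite, so one of them is opposite to its conjugate.

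The intersection of these two parabolic subgroups is defined over $k$, and has a factor of type $\A_5$, with simple roots $\alpha_2,\alpha_4,\dots,\alpha_7$. The connected centralizer $\bN$ of this factor is of type $\A_2$, with simple roots $\alpha_0,\alpha_1$. Over $K$, the chosen parabolic subgroup meets $\bN$ in a maximal parabolic subgroup, so $\bN_K$ is split. Hence $\bN$ is either split or the special unitary group of a 3-dimensional hermitian form over $K$. The trace form of such a form is a neighbour of a 3-fold Pfister form, and is isotropic as $I^3k=0$. Thus $\bN$ is quasi-split, and contains a split fundamental subgroup of $\bG$.
\end{proof}

\begin{Thm}\label{Tmain}
Let $k$ be a field of characteristic zero with $\cd k\leq2$, and let $\bG$ be a simply connected group of type $\E_7$ over $k$. Then $H^1(k,\bG)=1$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lsmall}, we may assume that the Tits algebra $D$ has index 8. Then $\bG$ and all its twists by $\bG$-torsors are anisotropic. A division algebra of degree 8 and exponent 2 contains a triquadratic extension of its centre \cite{Row}. Hence $D$ has index 4 over some quadratic extension $K$ of $k$.

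By Lemma \ref{Lsmall}, $\bG$ has an extremal element over $K$. It is opposite to its conjugate, since $\bG$ is anisotropic. The two generate the Lie algebra of a fundamental subgroup defined over $k$, whose type is a division algebra $Q$. Let $C$ be the conic of $Q$, and set $F=k(C)$. Then $\cd_2F\leq3$, and $\bG_F$ is isotropic. The index of $D_F$ is at most 4 by Section \ref{Sindex}. It is also at least 4, since $C$ has a $K$-point.

Let $\xi\in H^1(k,\bG)$. Since $r(\xi)=0$, Theorem \ref{TRost} shows that $\xi$ is trivial over $F$. In particular, ${}_\xi\bG$ has a split fundamental subgroup over $k(C)$, and we may apply Proposition \ref{Pchain} to it. Every elementary twist over $k$ is trivial, because the fundamental subgroups have no non-trivial torsors. Thus ${}_\xi\bG$ itself is isotropic or has a fundamental subgroup of type $Q$. The first alternative is excluded, and $\xi$ is trivial by Remark \ref{RBP}.
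\end{proof}

\subsection{Consequences}\label{Scons}
We first remove the assumption on the characteristic by a standard lifting argument; more general transfer results are proved in \cite{Gil1} and \cite{ILA}.

\begin{Cor}\label{Cperfect}
Serre's Conjecture II holds for groups of type $\E_7$ over every perfect field $k$ with $\cd k\leq2$.
\end{Cor}

\begin{proof}
Assume that $k$ has characteristic $p>0$, and let $W$ be its ring of Witt vectors. Let $L$ be obtained from the fraction field of $W$ by adjoining a compatible system of $n$th roots of $p$ for all $n$. Then $L$ is henselian, with residue field $k$ and divisible value group. Its inertia group is therefore a pro-$p$ group, and it has cohomological dimension at most 1 by Lang's theorem. Since $\cd_pk\leq1$, we get $\cd L\leq2$.

A simply connected group of type $\E_7$ over $k$, and a torsor under it, lift to $W$ by Hensel's lemma. By Theorem \ref{Tmain}, the lifted torsor is trivial over $L$. It is then trivial over the fraction field of a complete discrete valuation ring $W'\supset W$ with residue field $k$. A generically trivial torsor under a semisimple group scheme over such a ring is trivial \cite{BrT}. Reduction to $k$ completes the proof.
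\end{proof}

\begin{Cor}\label{Cclass}
Over a perfect field $k$ with $\cd k\leq2$, two simply connected groups of type $\E_7$ are isomorphic if and only if they have the same Tits algebra.
\end{Cor}

\begin{proof}
If the Tits algebras agree, then each group is a twist of the other by a torsor under it, and this torsor is trivial by Corollary \ref{Cperfect}. The converse is clear.
\end{proof}

\begin{Rk}
In characteristic not 2 or 3, Corollary \ref{Cclass} and \cite{Gar2} show that a twisted Freudenthal triple system over such a field is determined by its underlying algebra of degree 56. Together with \cite{BP} and Weil restriction, Theorem \ref{Tmain} also shows that, in characteristic zero, Serre's Conjecture II holds for all groups having no factor of type $\E_6$, $\E_8$ or trialitarian $\D_4$.
\end{Rk}

\begin{thebibliography}{KMRT}

\bibitem[Als]{Als} S.\ Alsaody, \emph{Groups of type $\E_6$ and $\E_7$ over rings via Brown algebras and related torsors}, arXiv:2210.15924.

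\bibitem[Ara]{Ara} J.\ Kr.\ Arason, \emph{Cohomologische Invarianten quadratischer Formen}, J.\ Algebra 36 (1975), 448--491.

\bibitem[BP]{BP} E.\ Bayer-Fluckiger and R.\ Parimala, \emph{Galois cohomology of the classical groups over fields of cohomological dimension $\leq2$}, Invent.\ Math.\ 122 (1995), 195--229.

\bibitem[Ber]{Ber} G.\ Berhuy, \emph{Cohomological invariants of quaternionic skew-hermitian forms}, Arch.\ Math.\ 88 (2007), 434--447.

\bibitem[BT]{BT} A.\ Borel and J.\ Tits, \emph{Groupes r\'eductifs}, Publ.\ Math.\ IH\'ES 27 (1965), 55--150.

\bibitem[BrT]{BrT} F.\ Bruhat and J.\ Tits, \emph{Groupes alg\'ebriques sur un corps local. Chapitre III}, J.\ Fac.\ Sci.\ Univ.\ Tokyo 34 (1987), 671--698.

\bibitem[Car]{Car} R.\ W.\ Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[Che]{Che} V.\ Chernousov, \emph{The kernel of the Rost invariant, Serre's conjecture II and the Hasse principle for quasi-split groups ${}^{3,6}\D_4$, $\E_6$, $\E_7$}, Math.\ Ann.\ 326 (2003), 297--330.

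\bibitem[CSUW]{CSUW} A.\ M.\ Cohen, A.\ Steinbach, R.\ Ushirobira and D.\ Wales, \emph{Lie algebras generated by extremal elements}, J.\ Algebra 236 (2001), 122--154.

\bibitem[dJHS]{dJHS} A.\ J.\ de Jong, X.\ He and J.\ Starr, \emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ.\ Math.\ IH\'ES 114 (2011), 1--85.

\bibitem[Dej]{Dej} I.\ Dejaiffe, \emph{Formes antihermitiennes devenant hyperboliques sur un corps de d\'eploiement}, C.\ R.\ Acad.\ Sci.\ Paris 332 (2001), 105--108.

\bibitem[Gar1]{Gar1} S.\ Garibaldi, \emph{The Rost invariant has trivial kernel for quasi-split groups of low rank}, Comment.\ Math.\ Helv.\ 76 (2001), 684--711.

\bibitem[Gar2]{Gar2} S.\ Garibaldi, \emph{Groups of type $\E_7$ over arbitrary fields}, Comm.\ Algebra 29 (2001), 2689--2710.

\bibitem[GMS]{GMS} S.\ Garibaldi, A.\ Merkurjev and J.-P.\ Serre, \emph{Cohomological invariants in Galois cohomology}, University Lecture Series 28, AMS, 2003.

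\bibitem[GPS]{GPS} S.\ Garibaldi, V.\ Petrov and N.\ Semenov, \emph{Shells of twisted flag varieties and the Rost invariant}, Duke Math.\ J.\ 165 (2016), 285--339.

\bibitem[GHZ]{GHZ} N.\ Geldhauser, A.\ Henke and M.\ Zhykhovich, \emph{Motives, cohomological invariants and the Freudenthal magic square}, arXiv:2603.10617.

\bibitem[Gil1]{Gil1} P.\ Gille, \emph{Invariants cohomologiques de Rost en caract\'eristique positive}, $K$-Theory 21 (2000), 57--100.

\bibitem[Gil2]{Gil2} P.\ Gille, \emph{Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de dimension cohomologique $\leq2$}, Compositio Math.\ 125 (2001), 283--325.

\bibitem[Gil3]{Gil3} P.\ Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique $\leq2$}, Lecture Notes in Math.\ 2238, Springer, 2019.

\bibitem[ILA]{ILA} D.\ Izquierdo and G.\ Lucchini Arteche, \emph{Transfer principles for Galois cohomology and Serre's conjecture II}, preprint, 2023.

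\bibitem[KRS]{KRS} B.\ Kahn, M.\ Rost and R.\ Sujatha, \emph{Unramified cohomology of quadrics, I}, Amer.\ J.\ Math.\ 120 (1998), 841--891.

\bibitem[Kne]{Kne} M.\ Knebusch, \emph{Generic splitting of quadratic forms, II}, Proc.\ London Math.\ Soc.\ 34 (1977), 1--31.

\bibitem[KMRT]{KMRT} M.-A.\ Knus, A.\ Merkurjev, M.\ Rost and J.-P.\ Tignol, \emph{The book of involutions}, Colloquium Publications 44, AMS, 1998.

\bibitem[Lam]{Lam} T.\ Y.\ Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Math.\ 67, AMS, 2005.

\bibitem[Mer]{Mer} A.\ Merkurjev, \emph{Simple algebras and quadratic forms}, Math.\ USSR-Izv.\ 38 (1992), 215--221.

\bibitem[OVV]{OVV} D.\ Orlov, A.\ Vishik and V.\ Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann.\ of Math.\ 165 (2007), 1--13.

\bibitem[PSS]{PSS} R.\ Parimala, R.\ Sridharan and V.\ Suresh, \emph{Hermitian analogue of a theorem of Springer}, J.\ Algebra 243 (2001), 780--789.

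\bibitem[Ros]{Ros} M.\ Rost, \emph{On quadratic forms isotropic over the function field of a conic}, Math.\ Ann.\ 288 (1990), 511--513.

\bibitem[Row]{Row} L.\ H.\ Rowen, \emph{Central simple algebras}, Israel J.\ Math.\ 29 (1978), 285--301.

\bibitem[Ser]{Ser} J.-P.\ Serre, \emph{Cohomologie galoisienne: progr\`es et probl\`emes}, Ast\'erisque 227 (1995), 229--257.

\bibitem[Tit1]{Tit1} J.\ Tits, \emph{Classification of algebraic semisimple groups}, Proc.\ Sympos.\ Pure Math.\ 9, AMS, 1966, 33--62.

\bibitem[Tit2]{Tit2} J.\ Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J.\ Reine Angew.\ Math.\ 247 (1971), 196--220.

\bibitem[Voe]{Voe} V.\ Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ.\ Math.\ IH\'ES 98 (2003), 59--104.

\end{thebibliography}

\end{document}
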